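\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\db}{\bar\partial}
\newcommand{\ddb}{\partial\bar\partial}
\newcommand{\one}{\mathbf 1}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\supp}{supp}

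\title{\textbf{Through the birth of a gap in the 2D Coulomb gas:\\ uniform asymptotics without symmetry}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the planar Coulomb gas at $\beta=2$ while a gap opens inside its droplet, for smooth potentials with no symmetry. Generically the gap is born at a point. For this transition we expand the logarithm of the partition function, relative to a non-critical one, up to the constant term and uniformly from the subcritical to the supercritical phase. The expansion is governed by a new scaling function, whose two tails account for the jump of the Euler characteristic. At the critical time the coefficient of $\log n$ is not topological: it varies continuously with the anisotropy of the zero of the density. We also obtain the double scaling limit of the correlation kernel. For a gap born along an arbitrary smooth closed curve, we find the double scaling limits of the kernel and of the term of order $n^{1/4}$.
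\end{abstract}

\tableofcontents

\section{Introduction}
The two-dimensional Coulomb gas at inverse temperature $\beta=2$ consists of $n$ points in $\C$ with law
\begin{equation}
\frac1{Z_n(Q)}\prod_{j<k}|z_j-z_k|^2\prod_{j=1}^ne^{-nQ(z_j)}\,dA(z_j),\qquad dA=dx\,dy .
\end{equation}
These points are the eigenvalues of a random normal matrix. They form a determinantal process with kernel $K_n(z,w)=k_n(z,w)e^{-n(Q(z)+Q(w))/2}$, where $k_n$ is the reproducing kernel of the polynomials of degree less than $n$ in $L^2(e^{-nQ}dA)$. As $n\to\infty$ they fill a compact droplet according to the equilibrium measure $\mu_Q$, which minimises
\[
\iint\log\frac1{|z-w|}\,d\mu(z)d\mu(w)+\int Q\,d\mu
\]
among probability measures \cite{ST}. We write $I_Q$ for the minimum, and $E_Q=\int\log(\Delta Q/4)\,d\mu_Q$ for the entropy.

For a connected droplet with smooth boundary and Euler characteristic $\chi$, on which $\Delta Q>0$, the predictions of \cite{JMP,ZW} read
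\begin{equation}\label{eq:ZW}
\log Z_n=-n^2I_Q+\frac n2\log n+\Big(\frac{\log(2\pi^3)}2-1-\frac{E_Q}2\Big)n+\frac{6-\chi}{12}\log n+\mathrm{const}+o(1).
\end{equation}
The terms down to order $n$, and their analogues for all $\beta$, are due to Lebl\'e and Serfaty \cite{LS}. For radial potentials see \cite{BKS,ACC}, for solvable non-radial ones \cite{BSY,BYY}, and for related expansions of linear statistics \cite{BLS}.

Formula \eqref{eq:ZW} cannot hold uniformly when $Q$ varies and $\chi$ jumps. On the real line, the opening of a gap is described by the Painlev\'e II equation \cite{BI,CK}. In the plane, \cite{BSY} treats a solvable model in which an existing hole merges with the exterior of the droplet. The birth of a gap in the bulk was taken up by Allard and Lahiry \cite{AL}. For radial potentials whose Laplacian vanishes on a circle, they found a term of order $n^{1/4}$ in $\log Z_n$ and a new local kernel. They ask what happens without radial symmetry, and what happens in the double scaling limit in which the gap actually opens. Kernels at zeros of $\Delta Q$ were also studied in \cite{AS,AKS,MS}, and free energies with a conformal singularity in \cite{B}, in each case for a fixed potential.

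In this article we follow the transition itself, with no symmetry assumption. For a generic family $Q_t$ the gap is born at one point. Our main result, Theorem \ref{thm:point}, describes this transition up to an error $o(1)$, uniformly for $t$ in a fixed interval around the critical time. It thus covers microscopic, mesoscopic and macroscopic gaps at once. Theorems \ref{thm:curve} and \ref{thm:kernel} solve the double scaling problem of \cite{AL} along an arbitrary smooth closed curve, and give the limiting kernel in the generic case.

The proof fills in the critical set on a scale $\eps$ and lets $\eps$ decrease one scale at a time. At each scale the effective large parameter is $n\eps^4$, and the local Bergman kernel expansion \cite{BBS} applies. Once the gap is open, we factor the partition function according to the order of vanishing at a point of the gap. The factors are norms of the root functions of Hedenmalm and Wennman \cite{HW1,HW2}. We need them uniformly and for smooth potentials, and we obtain this from the first step of Hedenmalm's soft Riemann--Hilbert ansatz \cite{H}. The norms are then summed by the Euler--Maclaurin formula, as in \cite{BKS,AL}.

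\section{Main results}
\subsection{Presentation of the model}
All potentials are continuous and satisfy $\liminf_{z\to\infty}Q(z)/\log|z|^2>1$. Let $\check Q$ be the largest subharmonic minorant of $Q$ that is at most $\log|z|^2+O(1)$ at infinity. We call $S_Q=\{\check Q=Q\}$ the droplet. One has $\mu_Q=\frac1\pi\ddb\check Q$. Where $Q$ is smooth, $\check Q$ is $C^{1,1}$ and
\[
d\mu_Q=\tfrac1\pi B_Q\one_{S_Q}\,dA,\qquad B_Q:=\ddb Q=\Delta Q/4;
\]
see \cite{ST,HM}.

Fix a bounded domain $\Omega$ with smooth boundary and a family $(Q_t)_{|t|\le t_0}$. We assume that $(t,z)\mapsto Q_t(z)$ is smooth on $[-t_0,t_0]\times\overline\Omega$, and that each $S_{Q_t}$ contains a neighbourhood of $\partial\Omega$. Nothing is assumed about the rest of the droplet. Finally, $\Delta Q_0>0$ on $\overline\Omega\setminus\Gamma$, where $\Gamma\subset\Omega$ is of one of two types.
\begin{itemize}
\item[(P)] $\Gamma$ is a point. There $\Delta Q_0$ vanishes, its Hessian is positive definite, and $\partial_t\Delta Q_t|_{t=0}<0$.
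\item[(C)] $\Gamma$ is a smooth Jordan curve with unit normal $\nu$. On it $\Delta Q_0=0$ and $\gamma:=\partial_\nu^2\Delta Q_0>0$. We put $\eta:=-\partial_t\Delta Q_t|_{t=0}$ on $\Gamma$. This function may change sign.
\end{itemize}
Case (P) is the generic way for the minimum of $\Delta Q_t$ to cross zero. Case (C) contains the model of \cite{AL}.

In case (P) the local model is the anisotropic Mexican hat
\begin{equation}\label{eq:hat}
W_s(x+iy)=(\alpha x^2+\alpha^{-1}y^2-s)^2,\qquad \Delta W_s=ax^2+by^2-4(\alpha+\alpha^{-1})s,
\end{equation}
where $a=12\alpha^2+4$ and $b=12\alpha^{-2}+4$. The map $\alpha\mapsto a/b$ is a bijection of $(0,\infty)$. So, after a similarity of the plane and a rescaling of $t$, we may and do assume that $\Gamma=\{0\}$ and
\begin{equation}\label{eq:norm}
\Delta Q_t=\Delta W_t+O(|z|^3+|t||z|+t^2).
\end{equation}
Here $a/b$ is the ratio of the eigenvalues of the Hessian of $\Delta Q_0$. We set
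\begin{equation}
\kappa:=\frac{a+b}{48\sqrt{ab}}\in\Big[\frac1{24},\infty\Big).
\end{equation}

To isolate the transition from the outer boundary, we compare $Q_t$ with a smooth \emph{reference family} $\hat Q_t$. It equals $Q_t$ outside a fixed compact subset of $\Omega$, and $\Delta\hat Q_t>0$ on $\overline\Omega$. Such families exist for small $t$; see \eqref{eq:reg}. For two potentials of this kind put
\begin{equation}
\cG_n(Q,Q'):=\log\frac{Z_n(Q)}{Z_n(Q')}+n^2(I_Q-I_{Q'})+\frac n2(E_Q-E_{Q'}).
\end{equation}
The two equilibrium measures agree outside $\Omega$, and the entropies are integrated over $\Omega$ only. The quantity $\cG_n$ is invariant under similarities, and $\cG_n(Q,Q'')=\cG_n(Q,Q')+\cG_n(Q',Q'')$. We also need the Liouville functional and, in case (P), its finite part at $Q_0$:
\begin{equation}\label{eq:L}
\cL(Q;X):=\frac1{48\pi}\int_X|\nabla\log\Delta Q|^2dA,\qquad
\cL^0:=\lim_{r\to0}\big[\cL(Q_0;\Omega\setminus r\D)+4\kappa\log r\big].
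\end{equation}
We abbreviate $\cL(Q)=\cL(Q;\Omega)$.

\subsection{Statement of results}
\begin{theorem}\label{thm:point}
Assume \textup{(P)}. There are $t_1>0$, a continuous function $\cC$ on $[-t_1,t_1]$, and a continuous function $\cF_\alpha$ on $\R$ depending only on $\alpha$, such that as $n\to\infty$,
\begin{equation}\label{eq:main}
\log\frac{Z_n(Q_t)}{Z_n(\hat Q_t)}=-n^2(I_{Q_t}-I_{\hat Q_t})-\frac n2(E_{Q_t}-E_{\hat Q_t})+\kappa\log n+\cF_\alpha(t\sqrt n)+\cC(t)+o(1),
\end{equation}
uniformly for $|t|\le t_1$. One has $\cC(0)=\cL^0-\cL(\hat Q_0)$. For constants $c_\pm$ depending only on $\alpha$,
\begin{equation}\label{eq:tails}
\cF_\alpha(s)=\begin{cases}-2\kappa\log|s|+c_-+O(s^{-2}),&s\to-\infty,\\[2pt]
\big(\tfrac16-2\kappa\big)\log s+c_++O(s^{-2}),&s\to+\infty.\end{cases}
\end{equation}
\end{theorem}
The function $\cF_\alpha$ is given in \eqref{eq:F} in terms of the Bergman kernel of the Mexican hat.

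\begin{remark}
For fixed $t$, the total coefficient of $\log n$ in \eqref{eq:main} is
\[
0\quad(t<0),\qquad \kappa\quad(t=0),\qquad \tfrac1{12}\quad(t>0).
\]
The last value is the one predicted by \eqref{eq:ZW} when $\chi$ drops by one. The critical value is the midpoint $1/24$ only when the zero is isotropic. In general it is determined neither by the topology nor by the order of vanishing, and it can be arbitrarily large.
\end{remark}

The leading term shows that the phase transition is of fourth order.

\begin{proposition}\label{prop:order}
Assume \textup{(P)}. For small $t\le0$ one has $\Omega\subset S_{Q_t}$. For small $t>0$ the set $t^{-1/2}(\Omega\setminus S_{Q_t})$ is a Jordan domain that converges to the ellipse $\{\alpha x^2+\alpha^{-1}y^2<1\}$ as $t\to 0$. With $t_+=\max(t,0)$,
\[
I_{Q_t}-I_{\hat Q_t}=(\text{a smooth function of }t)+\frac{\alpha+\alpha^{-1}}{12}\,t_+^4+O(t_+^{9/2}).
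\]
\end{proposition}

We turn to curves. For a function $w$ on $\R$, let $x_k$ be the maximiser of $kx-w(x)$, and define
\begin{equation}\label{eq:Psi}
P_w(k):=\int_\R e^{kx-w(x)}dx,\qquad
\Psi[w]:=\frac1{4\pi}\int_\R\log\bigg(P_w(k)\,e^{w(x_k)-kx_k}\sqrt{\frac{w''(x_k)}{2\pi}}\bigg)dk.
\end{equation}
Thus $\Psi[w]$ is the integrated logarithmic error of Laplace's method. We use it for the double wells
\[
w_\sigma(x)=\frac{x^4}{24}-\frac{\sigma x^2}2,
\]
for which $P_{w_\sigma}$ is a Pearcey integral. The integral defining $\Psi[w_\sigma]$ converges, since the integrand is $O(|k|^{-4/3})$ at infinity and has at most a logarithmic singularity at $0$.

\begin{theorem}\label{thm:curve}
Assume \textup{(C)} and let $t_n\sqrt n\to s\in\R$. Put $\sigma(p)=s\,\eta(p)/\sqrt{\gamma(p)}$ for $p\in\Gamma$. Then
\[
\cG_n(Q_{t_n},\hat Q_{t_n})=n^{1/4}\int_\Gamma\gamma(p)^{1/4}\,\Psi[w_{\sigma(p)}]\,|dp|+o(n^{1/4}).
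\]
\end{theorem}
For a circle and $s=0$, the substitution $k=x^3/6$ gives the coefficient found in \cite{AL}.

For a continuous function $W$ on $\C$, let $k_W$ be the reproducing kernel of the entire functions in $L^2(e^{-W}dA)$. Put $\cK_W(z,w)=k_W(z,w)e^{-(W(z)+W(w))/2}$.

\begin{theorem}\label{thm:kernel}
Let $t_n\sqrt n\to s\in\R$, and let $K_n$ be the kernel for $Q_{t_n}$. The following limits hold locally uniformly in $\xi_1,\xi_2\in\C$, up to a unimodular cocycle.
\begin{itemize}
\item In case \textup{(P)}, $n^{-1/2}K_n(n^{-1/4}\xi_1,n^{-1/4}\xi_2)\to\cK_{W_s}(\xi_1,\xi_2)$.
\item In case \textup{(C)}, let $p\in\Gamma$, $\sigma=\sigma(p)$ and $z_j=p+\nu(p)\,\xi_j\,(\gamma(p)n)^{-1/4}$. Then
\begin{equation}\label{eq:ringkernel}
\frac{K_n(z_1,z_2)}{\sqrt{\gamma(p)n}}\to\frac{e^{-(w_\sigma(\Re\xi_1)+w_\sigma(\Re\xi_2))/2}}{4\pi}\int_\R\frac{e^{k(\xi_1+\bar\xi_2)/2}}{P_{w_\sigma}(k)}\,dk .
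\end{equation}
\end{itemize}
\end{theorem}

\subsection{Example of potential}
Let $v\in C_c^\infty(\D)$ be real, and suppose that $\Delta v$ attains its minimum at a single, non-degenerate point. This is a generic condition. Scale $v$ so that the minimum is $-4$, and put
\[
Q_t=|z|^2+(1+t)v,\qquad\hat Q_t=|z|^2 .
\]
Then (P) holds in a disc $\Omega\Subset\D$ containing $\supp v$. The condition on the droplet follows from the subharmonic minorant \eqref{eq:reg}. The ratio in \eqref{eq:main} is
\[
\mathbb E_{\rm Ginibre}\exp\Big(-(1+t)\,n\sum_{j}v(z_j)\Big).
\]
So Theorem \ref{thm:point} gives, up to a factor $1+o(1)$, the Laplace transform of a generic bulk linear statistic of the Ginibre ensemble through its first large deviation phase transition. Since $Z_n(|z|^2)=n!\prod_{j<n}\pi j!\,n^{-j-1}$, it also gives $\log Z_n(Q_t)$ itself. The coefficient of $\log n$ is $\frac5{12}$ before the transition, $\frac5{12}+\kappa$ at the critical time, and $\frac12$ afterwards.

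\medskip
Section \ref{sec:prelim} collects the tools that do not involve the edge of the gap. Section \ref{sec:norms} expands the norms associated with an open gap. Section \ref{sec:Z} proves Theorems \ref{thm:point} and \ref{thm:curve} and Proposition \ref{prop:order}, and Section \ref{sec:local} proves Theorem \ref{thm:kernel}.

\section{Preliminaries and notations}\label{sec:prelim}
\subsection{Charts}
A continuous subharmonic function $u\le Q$ that is harmonic on $\{u<Q\}$ and equals $\log|z|^2+O(1)$ at infinity is $\check Q$ \cite{ST}. This has the following consequence.
\begin{itemize}
\item[(M)] Let $S_Q$ contain a neighbourhood of the boundary of a bounded domain $X$, and let $Q'=Q$ outside a compact subset of $X$. Let $u\le Q'$ be continuous and subharmonic in $X$, harmonic on $\{u<Q'\}$, and equal to $Q$ near $\partial X$. Then $\check Q'=u$ in $X$ and $\check Q'=\check Q$ elsewhere.
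\end{itemize}
In this situation $\check Q-2\int\log|\cdot-w|\,d\mu_Q(w)$ is the same constant for both potentials. Green's formula then gives
\begin{equation}\label{eq:energy}
I_Q-I_{Q'}=\frac12\int(\check Q-\check Q')\,d(\mu_Q+\mu_{Q'})=\frac12\int_XQ\,d\mu_Q-\frac12\int_XQ'\,d\mu_{Q'} .
\end{equation}

A \emph{chart} with centre $z_0$, scale $\eps$ and strength $\Lambda$ is an identity
\[
nQ(z_0+\eps\nu z)=\Lambda q(z)+\Re g(z),\qquad z\in D,
\]
where $D$ is a disc centred at $0$, $|\nu|=1$ and $g$ is holomorphic. A polynomial $P$ of degree less than $n$ is represented by $p(z)=\eps P(z_0+\eps\nu z)e^{-g(z)/2}$. We write $\|p\|^2=\int_\C|P|^2e^{-nQ}dA$. The part of this integral lying in the chart is $\int_D|p|^2e^{-\Lambda q}dA$. The same norm is used for functions supported in $D$.

Changing $q$ to $q'$ on a compact subset of $D$ changes $Q$ to a new potential $Q'$, and we write $\cG(q,q')=\cG_n(Q,Q')$. If both droplets contain a neighbourhood of $\partial D$, then \eqref{eq:energy} yields
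\begin{equation}\label{eq:A}
\cG(q,q')=\log\frac{Z_n(Q)}{Z_n(Q')}+\cA(q)-\cA(q'),\qquad
\cA(q):=\frac1{2\pi}\int_{D\cap S}\big(\Lambda^2qB_q+\Lambda B_q\log B_q\big)dA,
\end{equation}
where $S$ is the droplet seen in the chart. The function $\Re g$ and the scale drop out, because $\mu_Q-\mu_{Q'}$ annihilates harmonic functions.

Estimates in a chart hold for $\Lambda$ large. \emph{Their constants depend only on finitely many derivatives of $q$ and on its non-degeneracy. They never depend on $n$, $\eps$, $g$, or on $Q$ outside the chart.}

\begin{lemma}\label{lem:dbar}
Let $\Phi$ be subharmonic on $\C$, with $\Phi\le n\log|z|^2+O(1)$ at infinity. Let $f\in C^1_c(\C)$, and suppose that $\ddb\Phi\ge m>0$ on $\{\db f\ne0\}$. Then there is a polynomial $P$ of degree less than $n$ with
\[
\int|f-P|^2e^{-\Phi}dA\le\frac1m\int|\db f|^2e^{-\Phi}dA,
\]
provided the right-hand side is finite.
\end{lemma}
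\begin{proof}
H\"ormander's estimate, in the form of \cite{D}, gives a solution $u$ of $\db u=\db f$ with this bound. The entire function $P=f-u$ has $|P|^2|z|^{-2n}$ integrable at infinity.
\end{proof}

\subsection{Non-critical deformations}
\begin{lemma}\label{lem:bulk}
Suppose a chart centred at $z_0$ lies in $S_Q$, and $B_q$ is bounded below on it by a positive constant. With $\mathsf b=nB_Q$, we have at $z_0$
\[
\pi K_n(z_0,z_0)=\mathsf b+\frac12\ddb\log\mathsf b+\frac16\ddb\Big(\frac{\ddb\log\mathsf b}{\mathsf b}\Big)+O(\eps^{-2}\Lambda^{-2}).
\]
\end{lemma}
\begin{proof}
Normalise $q(0)=0$. For every $M$, \cite[Section 2]{BBS} constructs from $q$ a cut-off approximate reproducing kernel $f$. It satisfies $\|\db f\|=O(\Lambda^{-M})$, and $|p(0)-\langle p,f\rangle|=O(\Lambda^{-M})\|p\|$ for all holomorphic $p$. By Lemma \ref{lem:dbar} with $\Phi=n\check Q$, the function $f$ is within $O(\Lambda^{-M})$ of a polynomial. Hence it is within $O(\Lambda^{-M})$ of the true reproducing kernel at $0$. As in \cite[Section 3]{BBS}, the diagonal therefore has the universal local expansion in powers of $1/\Lambda$. The displayed terms are its first three coefficients \cite{Lu,W}, for the twist by the canonical bundle; see also \cite{K}.
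\end{proof}

\begin{corollary}\label{cor:regular}
Let $Q^\lambda$, $0\le\lambda\le1$, be a smooth path of potentials. Suppose that $\partial_\lambda Q^\lambda$ is supported in a set of area $O(m\eps^2)$, and that $n\partial_\lambda Q^\lambda=O(\Lambda)$. Suppose also that Lemma \ref{lem:bulk} applies uniformly at all points of this set. Then
\[
\cG_n(Q^1,Q^0)=\cL(Q^1;X)-\cL(Q^0;X)+O(m/\Lambda),
\]
where $X$ is any neighbourhood of that set on whose closure $\Delta Q^\lambda>0$.
\end{corollary}
\begin{proof}
With $v=n\partial_\lambda Q^\lambda$ we have $\partial_\lambda\log Z_n=-\int vK_n(z,z)\,dA$. Integration by parts gives
\[
n^2\partial_\lambda I=\frac1\pi\int v\,\mathsf b,\qquad
\frac n2\partial_\lambda E=\frac1{2\pi}\int v\,\ddb\log\mathsf b,\qquad
\partial_\lambda\cL=-\frac1{6\pi}\int v\,\ddb\Big(\frac{\ddb\log\mathsf b}{\mathsf b}\Big).
\]
Insert Lemma \ref{lem:bulk} and integrate over $\lambda$.
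\end{proof}

\subsection{Filling in the critical set}
In case (C), for $p\in\Gamma$, we define the local model by
\[
W_s(x+iy)=\gamma(p)\frac{x^4}{24}-s\,\eta(p)\frac{x^2}2 .
\]
In case (P) we put $p=0$ and $\nu=1$. In both cases, subtract $W_t$ from $Q_t(p+\nu z)$, and then subtract the terms $z^j,\bar z^j$ with $j\le4$ of the Taylor expansion in $z$. The latter form a harmonic polynomial $\Re g_t$. By our assumptions, all remaining Taylor monomials $t^iz^j\bar z^k$ have $2i+j+k\ge5$. Therefore
\begin{equation}\label{eq:blow}
q_{\eps,s}(z):=\eps^{-4}\big(Q_{\eps^2s}(p+\eps\nu z)-\Re g_{\eps^2s}(\eps z)\big)
\end{equation}
is smooth in $(\eps,s,p,z)$ up to $\eps=0$, and $q_{0,s}=W_s$. This gives charts of scale $\eps$ and strength $n\eps^4$.

Choose a compactly supported smooth function $\psi\le0$ such that $\Delta(W_s+\psi)>0$ everywhere, for all $|s|\le1$ and all $p$. It is a function of $z$ in case (P) and of $x=\Re z$ in case (C). One can take
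\[
\psi(z)=\delta L^2(|z|^2-4L^2)\,\chi(z/L),
\]
where $\chi$ is a cutoff equal to $1$ for $|z|\le1$ and supported in $|z|\le2$, first $\delta$ is chosen small, and then $L$ is chosen large.

Let $d_\Gamma(z)=z$ in case (P). In case (C) let $d_\Gamma$ be the signed distance to $\Gamma$. For $|t|\le\eps^2\le\eps_0^2$, with $\eps_0$ small, put
\begin{equation}\label{eq:reg}
Q_t^\eps:=Q_t+\eps^4\psi(d_\Gamma/\eps).\qquad\text{Then}\quad\Delta Q_t^\eps\asymp|d_\Gamma|^2+\eps^2\quad\text{on }\overline\Omega .
\end{equation}
By (M), the droplet of $Q_t^\eps$ contains $\Omega$. Since $Q_t^\eps\le Q_t$, we get
\begin{equation}\label{eq:sandwich}
Q_t^\eps\le\check Q_t\le Q_t\quad\text{on }\Omega.
\end{equation}

Apply Corollary \ref{cor:regular} on each dyadic range of scales between $\eps$ and $\eps_0$, and once more to the segment from $Q_t^{\eps_0}$ to $\hat Q_t$. At scale $\eps'$ one has $\Lambda=n\eps'^4$, with $m=1$ in case (P) and $m=1/\eps'$ in case (C). The errors form a geometric series. Thus, for $n\eps^4$ larger than a fixed constant,
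\begin{equation}\label{eq:scales}
\cG_n(Q_t^\eps,\hat Q_t)=\cL(Q_t^\eps)-\cL(\hat Q_t)+\begin{cases}O\big(1/(n\eps^4)\big)&\text{in case (P)},\\ O\big(1/(n\eps^5)\big)&\text{in case (C)}.\end{cases}
\end{equation}

\subsection{The critical window}
Let $t_n\sqrt n\to s$ and $p_n\to p$ in $\Gamma$. Fix $R>\max(1,\sqrt{|s|})$, and put $\eps=Rn^{-1/4}$ and $\psi_R=R^4\psi(\cdot/R)$. Use the chart \eqref{eq:blow} centred at $p_n$, with scale $n^{-1/4}$ and strength $1$. In it, $Q_{t_n}$, $\check Q_{t_n}$ and $Q^\eps_{t_n}$ become functions $q_n$, $\check q_n$ and $q_n+\psi_n$. Here $q_n\to W_s$ and $\psi_n\to\psi_R$ smoothly on compact sets.

In case (P) let $\check W_s=(\alpha x^2+\alpha^{-1}y^2-s)_+^2$. In case (C) let $\check W_s$ be the convex envelope of $W_s$.

\begin{lemma}\label{lem:window}
\textup{(i)} For $\lambda\in[0,1]$, the rescaled correlation kernel of $q_n+\lambda\psi_n$ converges locally uniformly to $\cK_{W_s+\lambda\psi_R}$, up to a unimodular cocycle. It is locally bounded, uniformly in $\lambda$.

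\textup{(ii)} One has $\check q_n\to\check W_s$ locally uniformly. The functions $B_{q_n}$ and $B_{q_n}\log B_{q_n}$, multiplied by $\one_{\{\check q_n=q_n\}}$, are locally bounded and converge weakly to the corresponding functions for $W_s$.
\end{lemma}
\begin{proof}
(i) Put $W=W_s+\lambda\psi_R$, and let $\tilde k_n$ be the reproducing kernel in the chart. By the mean value inequality, elements of norm one are locally bounded. By Fatou's lemma, their limits have norm at most one in $L^2(e^{-W})$. Hence $\limsup\tilde k_n(z,z)\le k_W(z,z)$.

Conversely, let $f\in L^2(e^{-W})$ be entire, and multiply it by a cutoff $\chi(z/M)$. Apply Lemma \ref{lem:dbar} with $\Phi=n\check Q^\eps_{t_n}$. This weight is everywhere at most the actual weight. On every fixed disc, for large $n$, it differs from the actual weight by at most $\sup|\psi_R|$, and it has $\ddb\Phi\ge c>0$. We obtain polynomials within $C\|f\|/M$ of $\chi(z/M)f$, with $C$ independent of $M$. Letting $n\to\infty$ and then $M\to\infty$ gives $\liminf\tilde k_n(z,z)\ge k_W(z,z)$.

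The kernels are locally bounded and holomorphic in $(z,\bar w)$. So convergence on the diagonal implies locally uniform convergence. The imaginary part of $g$ produces the cocycle.

(ii) By \eqref{eq:sandwich} the functions $\check q_n$ are locally bounded, and so are their Laplacians. A subsequential limit $u$ is continuous and subharmonic. It is harmonic on $\{u<W_s\}$ and satisfies $W_s+\psi_R\le u\le W_s$.

The function $\check W_s$ is also subharmonic, at most $W_s$, and harmonic where it is below $W_s$. It equals $W_s$ far from $\supp\psi_R$. Thus $(u-\check W_s)_+$ and $(\check W_s-u)_+$ are bounded subharmonic functions on $\C$ that vanish somewhere. They therefore vanish identically.

It follows that the Laplacians converge weakly. Hence any weak-$*$ limit of $\one_{\{\check q_n=q_n\}}$ equals $\one_{\{\check W_s=W_s\}}$ wherever $B_{W_s}\neq0$. This proves the last claim, since $B\log|B|$ is a continuous function of $B$ vanishing at $0$.
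\end{proof}

For a weight depending only on $x$, Plancherel's theorem in $y$ shows that $f(z)=\int e^{kz/2}\hat f(k)dk$ has squared norm $4\pi\int|\hat f|^2P_w\,dk$. For our quartic weights all entire functions of finite norm have this form, by the Paley--Wiener argument. Thus
\begin{equation}\label{eq:1d}
k_{w(\Re z)}(\xi_1,\xi_2)=\frac1{4\pi}\int_\R\frac{e^{k(\xi_1+\bar\xi_2)/2}}{P_w(k)}\,dk .
\end{equation}

\section{Asymptotic expansion of the norms $h_j$}\label{sec:norms}
In this section $q\in C^\infty(\overline D)$ is the potential in a chart, $B=B_q$, and the droplet contains a neighbourhood of $\partial D$. Let $\cP_j$ be the space of polynomials, represented in the chart, that vanish to order at least $j$ at $0$. Define
\[
h_j:=\min\{\|p\|^2:\ p\in\cP_j,\ p(z)=z^j+O(z^{j+1})\}.
\]

\begin{definition}
Let $U\Subset D$ be a Jordan domain with $C^2$ boundary and $0\in U$. Let $\phi:U\to\D$ be conformal, with $\phi(0)=0$ and $\phi'(0)=1/\rho>0$. Let $H$ be holomorphic in $U$ with $\Re H=q$ on $\partial U$. For $\tau\ge0$ put
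\[
\check q_\tau=\Re H+\tau\log|\phi|^2\ \text{ in }U,\qquad\check q_\tau=q\ \text{ in }D\setminus U .
\]
We call $U=U_\tau$ a \emph{$\tau$-hole} of $q$ if $B>0$ on $\overline D\setminus U$, the function $\check q_\tau$ is $C^1$ across $\partial U$, and $\check q_\tau<q$ in $U$.
\end{definition}

In that case $\ddb\check q_\tau=\pi\tau\delta_0+B\one_{D\setminus U}$. By the maximum principle, $\check q_\tau$ is the largest subharmonic minorant of $q$ that is at most $\tau\log|z|^2+O(1)$ at $0$. So a $\tau$-hole is unique. By (M), a $0$-hole is the complement of the droplet in $D$.

For example, if $s>0$, the ellipse $\{\alpha x^2+\alpha^{-1}y^2<s\}$ is a $0$-hole of the Mexican hat $W_s$, with $H=0$. Indeed $\Delta W_s>0$ on and outside its boundary.

\begin{lemma}\label{lem:stable}
Let $q_0$ have a $0$-hole with smooth boundary, and fix a large integer $k$. There are $T>0$, an integer $k'$ and a neighbourhood $\cN$ of $q_0$ in $C^{k'}(\overline D)$ with the following property. Each $q\in\cN$ has a $\tau$-hole for $0\le\tau\le2T$, and $\phi^{-1}\in C^k(\overline\D)$ is a $C^k$ function of $(q,\tau)$.
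\end{lemma}
The proof is in Appendix \ref{app}. We take $k$ large enough for the finitely many differentiations below.

Let $\omega_\tau$ be the harmonic measure of $U_\tau$ at $0$, and put
\[
r(\tau):=\Re H(0)-\tau\log\rho^2=\lim_{z\to0}\big(\check q_\tau-\tau\log|z|^2\big),\qquad\ell(\tau):=\int\log B\,d\omega_\tau .
\]
The function $q-\check q_\tau$ vanishes to second order on the moving boundary. Hence $\partial_\tau\check q_\tau$ vanishes there, and so it equals $\log|\phi|^2\one_{U_\tau}$. Evaluating this identity at $0$ and taking its Laplacian gives
\begin{equation}\label{eq:HS}
r'=-\log\rho^2,\qquad\partial_\tau\big(\tfrac1\pi B\one_{U_\tau}dA\big)=\omega_\tau .
\end{equation}
In particular the holes expand with positive speed. Moreover $r-\tau r'=\int q\,d\omega_\tau$. Integrating in $\tau$, we obtain
\begin{equation}\label{eq:ident}
\int_0^\tau r=\frac{\tau r(\tau)}2+\frac1{2\pi}\int_{U_\tau\setminus U_0}qB\,dA,\qquad\int_0^\tau\ell=\frac1\pi\int_{U_\tau\setminus U_0}B\log B\,dA .
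\end{equation}

\begin{proposition}\label{prop:norms}
Let $(q,\tau)$ range over $\cN\times[0,2T]$, with $\cN$ and $T$ small, or over a compact smooth family of $\tau$-holes. Uniformly for $\tau=j/\Lambda$,
\[
\log h_j=-\Lambda r(\tau)-\frac{r'(\tau)+\ell(\tau)}2+\frac12\log\frac{2\pi^3}\Lambda+\frac{e(q,\tau)}\Lambda+O(\Lambda^{-2}),
\]
where $e$ is a $C^1$ function of $(q,\tau)$.
\end{proposition}
\begin{proof}
Write $U=U_\tau$, and let $d$ be the distance to $\partial U$.

\textbf{Step 1: A trial function.} Let $F$ be holomorphic and zero-free in $U$, with $|F|^2=\sqrt B\,|\phi'|$ on $\partial U$. Then $\log|F(0)|^2=\ell/2-\log\rho$. Extend $\phi$, $H$ and $F$ beyond $\partial U$ with many bounded derivatives. Their $\db$-derivatives vanish in $U$, so they are $O(d^7)$.

On a neighbourhood of $\overline U$ define $V$, negative inside $U$ and positive outside, by
\[
V^2=q-\Re H-\tau\log|\phi|^2 .
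\]
The right-hand side is $2Bd^2+O(d^3)$ near $\partial U$, and it is at least $cd^2$ throughout. So $V$ is regular near $\partial U$. On $\partial U$ we have
\begin{equation}\label{eq:dV}
\db V=\tfrac12\sqrt{2B}\;\phi\,|\phi'|/\phi',
\end{equation}
since $\phi|\phi'|/\phi'$ is the outward unit normal.

Let $\chi$ be a cutoff equal to $1$ near $\overline U$ and supported in the neighbourhood above. Put
\[
Y=\chi\,F\,\phi^je^{\Lambda H/2},\qquad\text{so that}\quad|Y|^2e^{-\Lambda q}=\chi^2|F|^2e^{-\Lambda V^2}.
\]
Apply Laplace's method in the normal direction, and use $\int_{\partial U}|\phi'||dz|=2\pi$. This gives
\begin{equation}\label{eq:Y}
\|Y\|^2=\sqrt{2\pi^3/\Lambda}\,\big(1+e(q,\tau)\Lambda^{-1}+O(\Lambda^{-2})\big).
\end{equation}
Here $e$ is a boundary integral involving finitely many derivatives of $q$, $\phi$, $H$ and $F$, so it is $C^1$ in $(q,\tau)$. The coefficient $y$ of $z^j$ in $Y$ satisfies
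\begin{equation}\label{eq:y}
\log|y|^2=\Lambda r+\ell/2-\log\rho=\Lambda r+(r'+\ell)/2 .
\end{equation}

\textbf{Step 2: Approximate orthogonality.} We claim that
\begin{equation}\label{eq:orth}
|\langle p,Y\rangle|\le C\Lambda^{-1}\|p\|\,\|Y\|,\qquad p\in\cP_{j+1}.
\end{equation}
Put $G=p\,\phi^{-j}e^{-\Lambda H/2}$. Then $G$ is holomorphic in $U$ and $G(0)=0$. Outside $U$ we have $|\db G|\le C\Lambda d^6|G|$. Furthermore
\[
\langle p,Y\rangle=\int\chi\,G\bar Fe^{-\Lambda V^2}dA,\qquad|G|^2e^{-\Lambda V^2}=|p|^2e^{-\Lambda q}.
\]

Let $A=-\sqrt2\,\partial\phi/(\phi F)$. It is holomorphic in $U$ except for a simple pole at $0$. By \eqref{eq:dV}, $-A\,\db V=\bar F$ on $\partial U$. So there is a $C^1$ function $A_1$ near $\partial U$ with
\[
-(A+2A_1V)\,\db V=\bar F .
\]
Let $\chi_1$ be a cutoff equal to $1$ near $\partial U$ and supported in a thin collar. Put
\[
\Theta=\chi_1\Big(A\int_V^\infty e^{-\Lambda x^2}dx+\frac{A_1}\Lambda e^{-\Lambda V^2}\Big)+(1-\chi_1)\one_U\,A\sqrt{\pi/\Lambda}.
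\]
Since $G(0)=0$, the product $G\Theta$ is $C^1$ with compact support. Where $\chi_1=1$,
\[
\db\Theta=\big(\bar F+\Lambda^{-1}\db A_1\big)e^{-\Lambda V^2}+\db A\int_V^\infty e^{-\Lambda x^2}dx .
\]

The derivatives $\db A$ and $\db G$ contribute only outside $U$, where the Gaussian tail is $O(e^{-\Lambda V^2})$. Inside $U$ the Gaussian integral differs from $\sqrt{\pi/\Lambda}$ by $O(e^{-\Lambda V^2})$. Where $\chi_1\ne1$, the distance $d$ is bounded below. Hence, on $\supp\chi$,
\[
\db(G\Theta)=Ge^{-\Lambda V^2}\big(\chi\bar F+O(\Lambda^{-1}+\Lambda d^6)\big).
\]
The left-hand side has integral zero. By the Cauchy--Schwarz inequality,
\[
|\langle p,Y\rangle|^2\le C\|p\|^2\int_{\supp\chi}(\Lambda^{-2}+\Lambda^2d^{12})e^{-c\Lambda d^2}dA\le C\|p\|^2\Lambda^{-5/2}.
\]
Together with \eqref{eq:Y}, this proves \eqref{eq:orth}.

\textbf{Step 3: Correction to a polynomial.} The function $\db Y$ vanishes in $U$. Outside $U$ we have $|\db Y|^2e^{-\Lambda q}\le C\Lambda^2d^{12}e^{-c\Lambda d^2}$. Thus $\|\db Y\|\le C\Lambda^{-2}\|Y\|$.

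Take $\chi_2\in C_c^\infty(D)$ equal to $1$ near $\overline U$. Let $\Phi=n\check Q$ outside the chart, and
\[
\Phi=\Lambda\check q_\tau+\chi_2\log|z|^2+\Re g\quad\text{in the chart}.
\]
For large $\Lambda$, the function $\Phi$ is subharmonic and $\Phi\le nQ+C$. On $D\setminus\overline U$ we have $|\Phi-nQ|\le C$ and $\ddb\Phi\ge c\Lambda$. Lemma \ref{lem:dbar} gives a polynomial $p_j$ with
\[
\|p_j-Y\|\le C\Lambda^{-5/2}\|Y\|.
\]
Since $e^{-\Phi}\asymp|z|^{-2j-2}$ near $0$, the difference $p_j-Y$ vanishes there to order $j+1$.

Let $\Pi$ be the orthogonal projection onto $\cP_{j+1}$. By \eqref{eq:orth},
\[
|y|^2h_j=\|p_j\|^2-\|\Pi p_j\|^2=\|Y\|^2\big(1+O(\Lambda^{-2})\big).
\]
Now use \eqref{eq:Y} and \eqref{eq:y}.
\end{proof}

Only finitely many norms are needed to compare two partition functions.

\begin{lemma}\label{lem:tail}
Let $q$ and $\tilde q$ have a common $T$-hole $U$, and let $v=\tilde q-q$ be supported in a fixed compact subset of $U$. With $J=\lceil T\Lambda\rceil$,
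\[
\log\frac{Z_n(Q)}{Z_n(\tilde Q)}=\sum_{j<J}\log\frac{h_j}{\tilde h_j}+O(e^{-c\Lambda}).
\]
\end{lemma}
\begin{proof}
The quantity $Z_n/n!$ is the Gram determinant of the monomials centred at $z_0$. Apply the Gram--Schmidt procedure from the top degree downwards. Up to a factor common to both potentials, we get $\prod_{j<J}h_j$ times the Gram determinant of $\cP_J$.

Along the path $q+\lambda v$, the logarithmic derivative of the latter determinant is $-\Lambda\int v\,\varrho\,dA$. Here $\varrho$ is the supremum of $|p|^2e^{-\Lambda(q+\lambda v)}$ over unit vectors $p\in\cP_J$. The mean value inequality on discs of radius $\Lambda^{-1/2}$ gives $|p|^2\le C\Lambda e^{\Lambda q}$ on $\partial U$. Since $J\ge T\Lambda$, the maximum principle then gives $|p|^2\le C\Lambda e^{\Lambda\check q_T}$ in $U$. On $\supp v$, both $q$ and $\tilde q$ exceed $\check q_T$ by a positive constant. So $\varrho$ is exponentially small there.
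\end{proof}

\section{Asymptotic expansion of $Z_n$}\label{sec:Z}
\subsection{Deforming and creating a hole}
For a function $u\in C^3$ and $\tau_i=J_i/\Lambda$ in a bounded interval, the Euler--Maclaurin formula reads
\[
\sum_{J_0\le j<J_1}u(j/\Lambda)=\Lambda\int_{\tau_0}^{\tau_1}u-\frac12[u]_{\tau_0}^{\tau_1}+\frac1{12\Lambda}[u']_{\tau_0}^{\tau_1}+O(\Lambda^{-2}).
\]
Apply it to Proposition \ref{prop:norms}. The boundary terms of order $\Lambda$ cancel, and we get
\begin{equation}\label{eq:sum}
\begin{aligned}
\sum_{J_0\le j<J_1}\log h_j={}&-\int_{\tau_0}^{\tau_1}\Big(\Lambda^2r+\frac\Lambda2\ell\Big)+\frac{J_1-J_0}2\log\frac{2\pi^3}\Lambda\\
&+\Big[\frac{r'}6+\frac\ell4\Big]_{\tau_0}^{\tau_1}+\int_{\tau_0}^{\tau_1}e+O(\Lambda^{-1}).
\end{aligned}
\end{equation}
In the second line the endpoints may be moved by $O(1/\Lambda)$.

In the setting of Lemma \ref{lem:tail}, the holes and the functions $r$ of the two potentials agree for $\tau\ge T$. So \eqref{eq:ident} gives
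\begin{equation}\label{eq:cancel}
\int_0^{J/\Lambda}\Big(\Lambda^2(r-\tilde r)+\frac\Lambda2(\ell-\tilde\ell)\Big)=\cA(q)-\cA(\tilde q).
\end{equation}

\begin{proposition}\label{prop:deform}
Let $q_0$ have a $0$-hole with smooth boundary, and let $D'\Subset D$. For $q,\tilde q$ close to $q_0$ in $C^{k'}$, with $\supp(q-\tilde q)\subset D'$,
\[
\cG(q,\tilde q)=c(q,\tilde q)+O(\Lambda^{-1}).
\]
The function $c$ is continuous and depends only on $q$ and $\tilde q$.
\end{proposition}
\begin{proof}
Choose a cutoff $\chi$ supported in the $T$-hole of $q_0$ and equal to $1$ near the closure of its $0$-hole. By Lemma \ref{lem:stable}, it has the same properties for all nearby potentials. Put $q'=q+\chi(\tilde q-q)$.

If $\tilde q-q$ is small, then $q'>\check q_T$ on $\supp\chi$. So $q$ and $q'$ have the same $\tau$-holes for $\tau\ge T$. Lemma \ref{lem:tail} and formulas \eqref{eq:sum}, \eqref{eq:cancel} and \eqref{eq:A} show that $\cG(q,q')$ has the claimed form.

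The difference $\tilde q-q'$ vanishes on a fixed neighbourhood of the closure of the $0$-hole of $q'$. So the hole does not move along the segment from $q'$ to $\tilde q$. Corollary \ref{cor:regular} applies to this segment and gives the claimed form for $\cG(q',\tilde q)$.
\end{proof}

To create a hole we use a single radial pair. Let $W^\circ=(|z|^2-1)^2$. Let $\hat W^\circ$ be a smooth radial function with $\Delta\hat W^\circ>0$, equal to $W^\circ$ for $|z|\ge2$, and equal to $|z|^2+c_0$ for $|z|^2\le4\delta$, for some constants $c_0$ and $\delta>0$. To construct it, write $u=|z|^2$, and choose $u\,\partial_u\hat W^\circ$ with positive derivative, equal to $u$ near $0$ and to $2u(u-1)$ for $u\ge4$.

\begin{lemma}\label{lem:radial}
In any chart with $D=4\D$, one has $\cG(W^\circ,\hat W^\circ)=\frac1{12}\log\Lambda+c^\circ+O(\Lambda^{-1})$ for a constant $c^\circ$.
\end{lemma}
\begin{proof}
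The $\tau$-holes are the discs on whose boundary $u\,\partial_uq=\tau$. They are common to both potentials for $\tau\ge24$, and we take $T=25$. Formula \eqref{eq:sum} applies to $W^\circ$ for $0\le j<J$. It applies to $\hat W^\circ$ for $J_0\le j<J$, where $J_0=\lceil\delta\Lambda\rceil$.

For $\hat W^\circ$ and $j<J_0$, use the trial function $\chi z^j$. Here $\chi$ is radial, equal to $1$ for $u\le3\delta$, and zero for $u\ge4\delta$. This function is exactly orthogonal to $\cP_{j+1}$. Correct it by Lemma \ref{lem:dbar}, with the weight built from $\Lambda\check q_{2\delta}$ as in Step 3 above. The correction vanishes to order $j+1$ at $0$ and is relatively exponentially small. Thus
\[
\hat h_j=e^{-\Lambda c_0}\pi j!\,\Lambda^{-j-1}\big(1+O(e^{-c\Lambda})\big).
\]
For $\tau\le 2\delta$ we have $\hat\ell=0$ and $\hat r=c_0+\tau-\tau\log\tau$. The expansion of the Barnes function,
\[
\sum_{j<J_0}\log j!=\frac{J_0^2}2\log J_0-\frac34J_0^2+\frac{J_0}2\log2\pi-\frac1{12}\log J_0+\zeta'(-1)+O(J_0^{-2}),
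\]
therefore gives
\[
\sum_{j<J_0}\log\hat h_j=-\Lambda^2\int_0^{J_0/\Lambda}\hat r+\frac{J_0}2\log\frac{2\pi^3}\Lambda-\frac1{12}\log(\delta\Lambda)+\zeta'(-1)+O(\Lambda^{-1}).
\]
This has the form \eqref{eq:sum}, with the additional term $-\frac1{12}\log\Lambda$. The identities \eqref{eq:ident} hold for $\hat W^\circ$ with $U_0=\emptyset$. We conclude by Lemma \ref{lem:tail}, \eqref{eq:cancel} and \eqref{eq:A}.
\end{proof}

\begin{proposition}\label{prop:create}
Assume \textup{(P)}. For $0<t\le t_1$, with $t_1$ small, and $nt^2$ larger than a fixed constant,
\[
\cG_n(Q_t,Q_t^{\sqrt t})=\frac1{12}\log(nt^2)+c(t)+O\Big(\frac1{nt^2}\Big).
\]
The function $c$ is continuous on $[0,t_1]$, and $c(0)$ depends only on $\alpha$ and $\psi$.
\end{proposition}
\begin{proof}
We work in the chart \eqref{eq:blow} with $\eps=\sqrt t$ and $\Lambda=nt^2$. There $Q_t$ becomes $q:=q_{\eps,1}$, and $Q_t^\eps$ becomes $q+\psi$.

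The polynomial $(1-\lambda)W_1+\lambda W^\circ$ has Laplacian $a'x^2+b'y^2-c'$ with positive coefficients. By \eqref{eq:hat} it is a multiple of a Mexican hat plus a harmonic polynomial. So it has an elliptic $0$-hole. Choose $L>4$ so that, for all $\lambda\in[0,1]$, these ellipses lie in $\frac L2\D$ and the Laplacians are at least $c|z|^2$ for $|z|\ge L$.

Let $\chi_0:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Put
\[
v=\chi_0\big(M^{-1}\log(|z|/L)\big)\,(W^\circ-W_1).
\]
Derivatives of the cutoff contribute $O(|z|^2/M)$ to $\Delta v$. Fix $M$ so large that $\Delta(W_1+\lambda v)>0$ for $|z|\ge L$. Then every $W_1+\lambda v$ has an elliptic $0$-hole.

Take a disc $D$ and a cutoff $\chi_D\in C_c^\infty(D)$ equal to $1$ on a disc containing the supports of $v$ and $\psi$. By \eqref{eq:sandwich}, the droplet of $Q_t$ contains a neighbourhood of $\partial D$. Put $q'=q+\chi_D(W_1-q)$. Both $q$ and $q'$ are smooth in $\eps$ and equal $W_1$ at $\eps=0$. Consider the chain
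\[
q\ \longrightarrow\ q'\ \longrightarrow\ q'+v\ \longrightarrow\ q'+v+(\hat W^\circ-W^\circ)\ \longrightarrow\ q+\psi .
\]
For small $\eps$, Proposition \ref{prop:deform} applies to the first step. By compactness of the path $W_1+\lambda v$, the second step splits into finitely many steps to which that proposition applies, and the subdivision does not depend on $\eps$. On $4\D$ we have $q'+v=W^\circ$, so the third step is Lemma \ref{lem:radial}. The last step joins two functions with positive Laplacian, and Corollary \ref{cor:regular} applies to the segment between them.

All resulting constants are continuous in $\eps\ge0$. At $\eps=0$ they involve only $W_1$ and $\psi$.
\end{proof}

\subsection{Point case}
In the critical window we use the notation of Lemma \ref{lem:window}. For a weight $q$ with envelope $\check q$, and a perturbation $\psi$, put $\hat q=q+\psi$ and $S=\{\check q=q\}$. Define
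\begin{equation}\label{eq:g}
\begin{aligned}
\mathfrak g[q,\psi]:={}&\psi\int_0^1\cK_{q+\lambda\psi}(z,z)\,d\lambda+\frac1{2\pi}(\check q-\hat q)(\one_SB_q+B_{\hat q})\\
&+\frac1{2\pi}\big(\one_SB_q\log B_q-B_{\hat q}\log B_{\hat q}\big).
\end{aligned}
\end{equation}
In both cases (P) and (C), differentiation of $\log Z_n$ in $\lambda$ and \eqref{eq:energy} give
\begin{equation}\label{eq:Gg}
\cG_n(Q_{t_n},Q^\eps_{t_n})=\int\mathfrak g[q_n,\psi_n]\,dA .
\end{equation}
Here the plane is dilated by $n^{1/4}$, and $\cK$ stands for the rescaled polynomial kernel. The integrand does not depend on the choice of $g$ in the chart. By \eqref{eq:sandwich}, it vanishes off the support of $\psi_n$.

\begin{proof}[Proof of Theorem \ref{thm:point}]
\textbf{Step 1: The Liouville term.} An elementary integral gives
\[
\frac1{48\pi}\int_0^{2\pi}\frac{4(a^2\cos^2\theta+b^2\sin^2\theta)}{(a\cos^2\theta+b\sin^2\theta)^2}\,d\theta=\frac{a+b}{12\sqrt{ab}}=4\kappa .
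\]
So $\cL(W_0;\{r<|z|<r'\})=4\kappa\log(r'/r)$. By \eqref{eq:norm}, the integrands for $Q_0$ and $W_0$ differ by $O(1/|z|)$. Hence the limit $\cL^0$ in \eqref{eq:L} exists. Similarly,
\[
\cL^\infty(W):=\lim_{M\to\infty}\big[\cL(W;M\D)-4\kappa\log M\big]
\]
exists whenever $\Delta W>0$ and $W=W_s$ outside a compact set.

Let $\eps\to0$ and $t/\eps^2\to s'\in[-1,1]$, with $|t|\le\eps^2$. We claim that
\begin{equation}\label{eq:Lasym}
\cL(Q_t^\eps)=-4\kappa\log\eps+\cL^0+\cL^\infty(W_{s'}+\psi)+o(1).
\end{equation}
Split $\Omega$ along $|z|=M\eps$, with $M$ large. The inner part tends to $\cL(W_{s'}+\psi;M\D)$. In the outer part, replacing $t$ by $0$ changes the integrand by $O(|t||z|^{-4})$, and hence the integral by $O(M^{-2})$. Letting $M\to\infty$ proves \eqref{eq:Lasym}. The same argument gives
\begin{equation}\label{eq:Lminus}
\cL(Q_t)=-2\kappa\log|t|+\cL^0+\cL^\infty(W_{-1})+o(1),\qquad t\uparrow0 .
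\end{equation}

\textbf{Step 2: Inside the window.} Let $t_n\sqrt n\to s\in\R$ and $\eps=Rn^{-1/4}$, with $R$ large. By \eqref{eq:Gg} and Lemma \ref{lem:window},
\[
\cG_n(Q_{t_n},Q_{t_n}^\eps)\to\int\mathfrak g[W_s,\psi_R]\,dA .
\]
By scaling, $\cL^\infty(W_s+\psi_R)=\cL^\infty(W_{s/R^2}+\psi)-4\kappa\log R$. Put $\cC(0)=\cL^0-\cL(\hat Q_0)$. Then \eqref{eq:scales} and \eqref{eq:Lasym} give
\[
\cG_n(Q_{t_n},\hat Q_{t_n})-\kappa\log n-\cC(0)=\int\mathfrak g[W_s,\psi_R]\,dA+\cL^\infty(W_s+\psi_R)+O(R^{-4})+o(1).
\]
Here $o(1)$ refers to $n\to\infty$ at fixed $R$, and the constant in $O(R^{-4})$ depends on neither $n$ nor $R$. The left-hand side does not involve $R$. Therefore the limit
\begin{equation}\label{eq:F}
\cF_\alpha(s):=\lim_{R\to\infty}\Big[\int\mathfrak g[W_s,\psi_R]\,dA+\cL^\infty(W_s+\psi_R)\Big]
\end{equation}
exists, and
\begin{equation}\label{eq:inner}
\cG_n(Q_{t_n},\hat Q_{t_n})-\kappa\log n\to\cF_\alpha(s)+\cC(0).
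\end{equation}
This also shows that $\cF_\alpha$ does not depend on $\psi$, so it depends only on $\alpha$. Since \eqref{eq:inner} holds along every sequence with $t_n\sqrt n\to s$, the function $\cF_\alpha$ is continuous.

\textbf{Step 3: Outside the window.} Put $s=t\sqrt n$, and suppose that $|s|$ exceeds a fixed constant.

For $t<0$ we have $\Delta Q_t\asymp|z|^2+|t|$. So Corollary \ref{cor:regular} applies, with $\eps=\sqrt{|t|}$, to the segment from $Q_t$ to $Q_t^\eps$. Together with \eqref{eq:scales}, it gives
\[
\cG_n(Q_t,\hat Q_t)=\cL(Q_t)-\cL(\hat Q_t)+O(s^{-2}).
\]
For $t>0$, Proposition \ref{prop:create} and \eqref{eq:scales} give
\[
\cG_n(Q_t,\hat Q_t)=\tfrac16\log s+c(t)+\cL(Q_t^{\sqrt t})-\cL(\hat Q_t)+O(s^{-2}).
\]
Set $c_-=\cL^\infty(W_{-1})$ and $c_+=c(0)+\cL^\infty(W_1+\psi)$. Define
\[
\cC(t)=2\kappa\log|t|-\cL(\hat Q_t)+\begin{cases}\cL(Q_t)-c_-,&t<0,\\ \cL(Q_t^{\sqrt t})+c(t)-c_+,&t>0.\end{cases}
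\]
By \eqref{eq:Lasym} and \eqref{eq:Lminus}, the function $\cC$ is continuous on $[-t_1,t_1]$, including at $0$. Let $\cF^\pm(s)$ denote the main terms in \eqref{eq:tails}. Since $2\kappa\log|t|=2\kappa\log|s|-\kappa\log n$, we have shown that
\begin{equation}\label{eq:outer}
\cG_n(Q_t,\hat Q_t)=\kappa\log n+\cF^\pm(s)+\cC(t)+O(s^{-2}),
\end{equation}
uniformly in $n$ and $|t|\le t_1$, where $\pm$ is the sign of $t$.

\textbf{Step 4: Matching.} Fix $s$ in \eqref{eq:outer} and let $n\to\infty$. Comparison with \eqref{eq:inner} proves \eqref{eq:tails}.

Finally, let $t_n\in[-t_1,t_1]$ be arbitrary. Every subsequence has a further subsequence along which $t_n\sqrt n$ has a limit in $[-\infty,\infty]$. If the limit is finite, the error in \eqref{eq:main} tends to zero by \eqref{eq:inner} and continuity. If it is infinite, the error tends to zero by \eqref{eq:outer} and \eqref{eq:tails}. This proves the uniformity.
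\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:order}]
For small $t\le0$, the potential $Q_t$ is subharmonic in $\Omega$, and (M) applies. For small $t>0$, apply Lemma \ref{lem:stable} to $q_{\sqrt t,1}$. By (M), the gap $U$ is $\sqrt t$ times a perturbation of order $\sqrt t$ of the ellipse.

By \eqref{eq:energy}, $I_{Q_t}-I_{\hat Q_t}$ is a smooth function of $t$ minus $\frac1{2\pi}\int_UQ_tB_{Q_t}dA$. In $U$ the function $\check Q_t$ is harmonic, and $Q_t-\check Q_t$ vanishes to second order on $\partial U$. So Green's formula gives
\[
-\frac1{2\pi}\int_UQ_tB_{Q_t}\,dA=\frac1{8\pi}\int_U|\nabla(Q_t-\check Q_t)|^2dA .
\]
By scaling, this is $t^4(1+O(\sqrt t))$ times the same integral for $W_1$. The latter equals
\[
(\alpha+\alpha^{-1})\int_0^1u(1-u)^2du=\frac{\alpha+\alpha^{-1}}{12}.\qedhere
\]
\end{proof}

\subsection{Curve case}
\begin{proof}[Proof of Theorem \ref{thm:curve}]
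Put $\eps=Rn^{-1/4}$, with $R$ large. By \eqref{eq:reg},
\[
\cL(Q_t^\eps)\le C\int_\Omega(d_\Gamma^2+\eps^2)^{-1}dA\le C/\eps .
\]
So \eqref{eq:scales} gives $\cG_n(Q^\eps_{t_n},\hat Q_{t_n})=O(n^{1/4}/R)$.

Cut $\Gamma$ into equal arcs of length asymptotic to $n^{-1/4}$, and cut the support of the integrand in \eqref{eq:Gg} along the corresponding normals. After dilation, a cell near $p$ converges to a rectangle of height one. By Lemma \ref{lem:window}, the integral over this cell tends to $\int_\R\mathfrak g[w,\psi_R]\,dx$, where $w(x)=W_s(x)$ is the model at $p$. The lemma allows moving centres, so the convergence is uniform in $p$ and the limit is continuous. Summing over the cells gives
\[
n^{-1/4}\cG_n(Q_{t_n},Q_{t_n}^\eps)\to\int_\Gamma\Big(\int_\R\mathfrak g[w,\psi_R]\,dx\Big)|dp| .
\]

We evaluate the three terms of \eqref{eq:g}. Put $\hat w=w+\psi_R$, and let $\hat x_k$ be the maximiser of $kx-\hat w(x)$. By \eqref{eq:1d}, the first term integrates to
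\[
-\frac1{4\pi}\int_0^1\int_\R\partial_\lambda\log P_{w+\lambda\psi_R}(k)\,dk\,d\lambda=\frac1{4\pi}\int_\R\log\frac{P_w}{P_{\hat w}}\,dk .
\]

For the second term, let $u_\lambda$ be the segment from $\hat w$ to the convex envelope $\check w$. Let $u_\lambda^*$ be its Legendre transform. Then $\partial_\lambda u_\lambda^*(k)=-(\check w-\hat w)(x)$ at the point where $u_\lambda'(x)=k$. Changing variables by $dk=u_\lambda''dx$ gives
\[
\frac1{8\pi}\int_\R(\check w-\hat w)(\check w''+\hat w'')\,dx=-\frac1{4\pi}\int_\R(w^*-\hat w^*)\,dk .
\]
The same change of variables turns the third term into
\[
\frac1{8\pi}\int_\R\log\frac{w''(x_k)}{\hat w''(\hat x_k)}\,dk .
\]
By \eqref{eq:Psi}, the sum of the three terms is $\Psi[w]-\Psi[\hat w]$.

Now $\hat w''\asymp R^2+x^2$, and for $j\geq3$ the $j$-th derivative of $\hat w$ is $O((R+|x|)^{4-j})$. By Laplace's method, the integrand defining $\Psi[\hat w]$ is $O((R+|\hat x_k|)^{-4})$. Since $dk=\hat w''dx$, we get $\Psi[\hat w]=O(1/R)$.

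Finally $w(x)=w_{\sigma(p)}(\gamma(p)^{1/4}x)$, so $\Psi[w]=\gamma(p)^{1/4}\Psi[w_{\sigma(p)}]$. Let $n\to\infty$, and then $R\to\infty$.
\end{proof}

\section{Local correlations}\label{sec:local}
\begin{proof}[Proof of Theorem \ref{thm:kernel}]
Take $\lambda=0$ in Lemma \ref{lem:window}(i). In case (P) this is the claim. In case (C), dilate by $\gamma(p)^{1/4}$, which turns $W_s$ into $w_{\sigma(p)}(\Re z)$, and use \eqref{eq:1d}.
\end{proof}

\begin{remark}
At $\sigma=0$, the substitution $k=x^3/6$ turns \eqref{eq:ringkernel} into $K_*/(4\pi)$, where $K_*$ is the kernel of \cite{AL}. As $\sigma\to-\infty$, we have $w_\sigma(x/\sqrt{|\sigma|})\to x^2/2$. By dominated convergence, the kernel \eqref{eq:ringkernel} on this scale tends to a Ginibre kernel, up to a cocycle. This is the interpolation anticipated in \cite{AL}. For $\sigma>0$ the limiting weight is not subharmonic, and the kernel describes a gap of microscopic width.

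In case (P) with $\alpha=1$, the limit is explicit:
\[
k_{W_s}(z,w)=\sum_{j\ge0}\frac{(z\bar w)^j}{\pi\int_0^\infty u^je^{-(u-s)^2}du}.
\]
At $s=0$ this is a Mittag-Leffler kernel, as in \cite{AS,AKS}.
\end{remark}

\section{Discussion and outlook}
We have described the generic birth of a gap at $\beta=2$ through the whole transition. Its local behaviour depends on two numbers, the anisotropy $\alpha$ and the rescaled time $s$. The same two numbers determine the singular part of the free energy.

Three limitations should be noted. First, our expansions are relative to a non-critical reference. They become absolute whenever $\log Z_n(\hat Q_t)$ is known, as in the Ginibre example. Second, we have not evaluated the constant $c_+$, and we do not know whether $\cF_\alpha$ satisfies a differential equation. Third, for curves we treat only the critical window, with error $o(n^{1/4})$. Beyond that window the droplet can disconnect, and one expects theta-function oscillations like those of \cite{ACC} to emerge. A uniform description of this regime remains open, as does the birth of a gap at other temperatures.

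\appendix
\section{Stability of holes}\label{app}
The stability of regular free boundaries goes back to Schaeffer \cite{S}. In the plane, the version we need follows from the ordinary implicit function theorem.

\begin{proof}[Proof of Lemma \ref{lem:stable}]
Let $\mathcal X$ be the real Banach space of holomorphic functions $f$ on $\D$ with boundary values in the Sobolev space $H^{k+1}(\partial\D)$, with $f(0)=0$ and $f'(0)\in\R$. Let $\Pi_-$ be the projection onto negative Fourier modes, and let $\mathcal Y=\Pi_-H^{k+1}(\partial\D)$. For $f\in\mathcal X$ and $\lambda\in\R$, consider the equation
\begin{equation}\label{eq:IFT}
\Pi_-[\partial q\circ f]-\frac{\tau+i\lambda}{f'(0)\,\zeta}=0\quad\text{in }\mathcal Y .
\end{equation}
If $k'$ is large, the left-hand side is a $C^k$ function of $(f,\lambda,q,\tau)$. It vanishes at $(f_0,0,q_0,0)$, where $f_0$ is the Riemann map onto the $0$-hole of $q_0$. Indeed $\partial q_0=H'/2$ on the boundary of that hole.

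Put $u=q_0-\Re H$ and $B=B_{q_0}$. Differentiating the identity $\partial u\circ f_0=0$ along the circle gives $\partial^2u\cdot\zeta f_0'=B\,\overline{\zeta f_0'}$. Write a variation of $f$ as $\dot f=\zeta f_0'm$, where $m$ is holomorphic and $m(0)$ is real. The term involving $H''$ is holomorphic, so $\Pi_-$ kills it. The derivative of \eqref{eq:IFT} in $(f,\lambda)$ is therefore
\[
\Pi_-\Big[\frac{\theta-i\dot\lambda}{\zeta f_0'}\Big],\qquad\theta:=2B|f_0'|^2\Re m .
\]
This is a composition of three isomorphisms:
\begin{itemize}
\item $\dot f\mapsto\theta$ maps $\mathcal X$ onto the real functions in $H^{k+1}(\partial\D)$;
\item $(\theta,\dot\lambda)\mapsto\Pi_-[(\theta-i\dot\lambda)/\zeta]$ maps onto $\mathcal Y$;
\item $y\mapsto\Pi_-[y/f_0']$ acts on $\mathcal Y$, with inverse $y\mapsto\Pi_-[f_0'y]$.
\end{itemize}
The implicit function theorem gives a solution $(f,\lambda)$ that is $C^k$ in $(q,\tau)$. Being close to $f_0$ in $C^1$, the map $f$ is univalent on $\overline\D$. Put $U=f(\D)$.

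Equation \eqref{eq:IFT} says that $\partial q=G+(\tau+i\lambda)/z$ on $\partial U$, with $G$ holomorphic in $U$. Since $\Re\oint\partial q\,dz=\frac12\oint dq=0$, we get $\lambda=0$. Hence $2\Re\int G\,dz+\tau\log|z|^2$ has the same gradient as $q$ on $\partial U$. After adding a constant, it also has the same values there. It is therefore $\check q_\tau$, and $\check q_\tau$ is $C^1$ across $\partial U$.

By continuity, $B_q>0$ on $\overline D\setminus U$. In a collar of $\partial U$ of fixed width, $q-\check q_\tau=2B_qd^2+O(d^3)$ is positive. On the rest of $U$ it is positive because $q-\Re H$ is close to its value for $q_0$, and $\tau\log|\phi|^2\le0$. So $U$ is a $\tau$-hole.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AL} M. Allard and S. Lahiry, \emph{Critical phenomena in 2D Coulomb gas: Birth of a gap}, arXiv:2509.24529.
\bibitem{ACC} Y. Ameur, C. Charlier and J. Cronvall, \emph{Free energy and fluctuations in the random normal matrix model with spectral gaps}, Constr. Approx. (2025).
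\bibitem{AKS} Y. Ameur, N.-G. Kang and S.-M. Seo, \emph{The random normal matrix model: insertion of a point charge}, Potential Anal. 58 (2023).
\bibitem{AS} Y. Ameur and S.-M. Seo, \emph{On bulk singularities in the random normal matrix model}, Constr. Approx. 47 (2018).
\bibitem{BBS} R. Berman, B. Berndtsson and J. Sj\"ostrand, \emph{A direct approach to Bergman kernel asymptotics for positive line bundles}, Ark. Mat. 46 (2008).
\bibitem{BI} P. Bleher and A. Its, \emph{Double scaling limit in the random matrix model: the Riemann--Hilbert approach}, Comm. Pure Appl. Math. 56 (2003).
\bibitem{BLS} P. Bourgade, P. Le Doussal and G. Schehr, \emph{Linear statistics in the Coulomb gas: cumulants beyond rotational invariance}, arXiv:2610.33659.
\bibitem{B} S.-S. Byun, \emph{Anomalous free energy expansions of planar Coulomb gases: multi-component and conformal singularity}, arXiv:2508.00316.
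\bibitem{BKS} S.-S. Byun, N.-G. Kang and S.-M. Seo, \emph{Partition functions of determinantal and Pfaffian Coulomb gases with radially symmetric potentials}, Comm. Math. Phys. 401 (2023).
\bibitem{BSY} S.-S. Byun, S.-M. Seo and M. Yang, \emph{Free energy expansions of a conditional GinUE and large deviations of the smallest eigenvalue of the LUE}, Comm. Pure Appl. Math. (2025).
\bibitem{BYY} S.-S. Byun, M. Yang and E. Yoo, \emph{Free energy expansion of determinantal Coulomb gases in the quadratic fields with a point charge}, arXiv:2605.29594.
\bibitem{CK} T. Claeys and A. Kuijlaars, \emph{Universality of the double scaling limit in random matrix models}, Comm. Pure Appl. Math. 59 (2006).
\bibitem{D} J.-P. Demailly, \emph{Estimations $L^2$ pour l'op\'erateur $\bar\partial$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete}, Ann. Sci. \'Ecole Norm. Sup. 15 (1982).
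\bibitem{H} H. Hedenmalm, \emph{Soft Riemann--Hilbert problems and planar orthogonal polynomials}, Comm. Pure Appl. Math. 77 (2024).
\bibitem{HM} H. Hedenmalm and N. Makarov, \emph{Coulomb gas ensembles and Laplacian growth}, Proc. London Math. Soc. 106 (2013).
\bibitem{HW1} H. Hedenmalm and A. Wennman, \emph{Planar orthogonal polynomials and boundary universality in the random normal matrix model}, Acta Math. 227 (2021).
\bibitem{HW2} H. Hedenmalm and A. Wennman, \emph{Off-spectral analysis of Bergman kernels}, Comm. Math. Phys. 373 (2020).
\bibitem{JMP} B. Jancovici, G. Manificat and C. Pisani, \emph{Coulomb systems seen as critical systems: finite-size effects in two dimensions}, J. Stat. Phys. 76 (1994).
\bibitem{K} S. Klevtsov, \emph{Random normal matrices, Bergman kernel and projective embeddings}, J. High Energy Phys. (2014), no. 1, 133.
\bibitem{LS} T. Lebl\'e and S. Serfaty, \emph{Large deviation principle for empirical fields of log and Riesz gases}, Invent. Math. 210 (2017).
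\bibitem{Lu} Z. Lu, \emph{On the lower order terms of the asymptotic expansion of Tian--Yau--Zelditch}, Amer. J. Math. 122 (2000).
\bibitem{MS} G. Marinescu and N. Savale, \emph{Bochner Laplacian and Bergman kernel expansion of semipositive line bundles on a Riemann surface}, Math. Ann. 389 (2024).
\bibitem{ST} E. B. Saff and V. Totik, \emph{Logarithmic Potentials with External Fields}, Springer, 1997.
\bibitem{S} D. G. Schaeffer, \emph{A stability theorem for the obstacle problem}, Adv. Math. 17 (1975).
\bibitem{W} X. Wang, \emph{Canonical metrics on stable vector bundles}, Comm. Anal. Geom. 13 (2005).
\bibitem{ZW} A. Zabrodin and P. Wiegmann, \emph{Large-$N$ expansion for the 2D Dyson gas}, J. Phys. A 39 (2006).
\end{thebibliography}
\end{document}
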